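\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\setlist[enumerate]{label=\textup{(\arabic*)}}

\newcommand{\Z}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\KKK}{\mathbb K}
\newcommand{\K}{\mathrm K}
\newcommand{\KK}{\mathrm{KK}}
\newcommand{\E}{\mathrm E}
\newcommand{\Kd}{\mathrm K\delta}
\newcommand{\KL}{\mathrm K_\Lambda}
\newcommand{\Boot}{\mathcal B}
\newcommand{\Cl}{\mathcal N}
\newcommand{\Cuntz}{\mathcal O}
\newcommand{\dn}{{\downarrow}}
\DeclareMathOperator{\Hom}{Hom}
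\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Prim}{Prim}

\title[Purely infinite $C^*$-algebras of real rank zero]{The $\K$-theoretical classification of purely infinite $C^*$-algebras of real rank zero}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Purely infinite $C^*$-algebras, real rank zero, classification, filtered $\K$-theory}
\subjclass[2020]{46L35, 46L80, 19K35}

\begin{document}

\begin{abstract}
We classify the separable nuclear purely infinite $C^*$-algebras of real rank zero whose ideals satisfy the Universal Coefficient Theorem. When there are finitely many ideals, the invariant consists of the $\K$-groups of the ideals and one class in $\Ext^2(\K_0,\K_1)$, and we determine its range. For arbitrary ideal lattices, the invariant is $\K$-theory with coefficients in three-term complexes. We also show that filtered $\K$-theory with $\Z/n$-coefficients is incomplete on this class, even for finitely many ideals.
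\end{abstract}

\maketitle

\section{Introduction}

The separable nuclear purely infinite $C^*$-algebras of real rank zero include all Cuntz--Krieger algebras with finitely many ideals, all purely infinite graph $C^*$-algebras, and their countable inductive limits. Subject to the Universal Coefficient Theorem (UCT), the simple ones were classified by Eberhard Kirchberg and N.~Christopher Phillips \cite{kirchberg,phillips}, and those with one non-trivial ideal by Mikael R{\o}rdam~\cite{rordam}. For general ideal lattices, Kirchberg reduced stable isomorphism to ideal-related $\KK$-equivalence~\cite{kirchberg,gabe}. This leaves the problem of recognizing such an equivalence from $\K$-theory.

The usual candidate for an invariant is \emph{filtered $\K$-theory}, which collects the six-term exact sequences of all subquotients. Gunnar Restorff classified purely infinite Cuntz--Krieger algebras by a reduced version of it~\cite{restorff}, whose range was found by Arklint, Bentmann and Katsura~\cite{range}. Filtered $\K$-theory is complete when the primitive ideal space is an accordion space, but not in general \cite{MN:filtrated,BK}. Real rank zero restores completeness for all four-point spaces but one; on the remaining space, isomorphisms of filtered $\K$-theory need not lift \cite{ARR1,ARR2}. Further spaces are treated under freeness assumptions in~\cite{reduction}.

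A different approach starts from the $\K$-groups of ideals alone. Rasmus Bentmann showed that these suffice, over any finite space, when all boundary maps vanish~\cite{bentmann}. Bentmann and Ralf Meyer added an obstruction class in an $\Ext^2$-group, and so classified purely infinite algebras over unique path spaces, as well as purely infinite graph $C^*$-algebras with finitely many ideals~\cite{BM}. Each of the $\K$-theoretical results above restricts either the ideal lattice or the $\K$-theory.

Our main purpose is to remove both restrictions for algebras of real rank zero. We use a variant of the Bentmann--Meyer invariant, written $\Kd$. It consists of $\K_0$ and $\K_1$, viewed as modules over the ordered set of compact ideals, and a class $\delta\in\Ext^2(\K_0,\K_1)$. We prove that every isomorphism of $\Kd$ lifts to a stable isomorphism whenever the ideal lattice is finite (Theorem~\ref{thm:main}). The same holds for any ideal lattice if all quotients have torsion-free $\K_1$-groups. This covers all countable inductive limits of purely infinite Cuntz--Krieger algebras.

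For finite lattices we also determine which triples $(\K_0,\K_1,\delta)$ occur (Theorem~\ref{thm:range}). Together, the two theorems give a purely algebraic list of the stable isomorphism classes, as \cite{restorff,range} do for Cuntz--Krieger algebras.

Real rank zero enters through one observation. Map a direct sum of copies of $\CC$ to the algebra so as to cover the $\K_0$-groups of all ideals. Then the mapping cone has no $\K_1$ and no boundary maps. Under the hypotheses above, its $\K_0$-module has projective dimension at most one, whatever the projective dimension of the $\K$-theory of the algebra itself. The homological facts behind this extend Bentmann's treatment of flabby cosheaves~\cite{bentmann}.

When torsion and infinitely many ideals are both present, $\Kd$ is incomplete. For this case we enlarge the total $\K$-theory of Dadarlat and Loring~\cite{DL} by allowing three-term complexes as coefficients. The resulting invariant is complete for the whole class (Theorem~\ref{thm:general}). We do not determine the range of either invariant for infinite lattices.

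One might hope that ordinary $\Z/n$-coefficients would be enough. We construct two non-isomorphic algebras in our class, with eleven primitive ideals, which have the same filtered $\K$-theory with all coefficients (Theorem~\ref{thm:example}). The last section contains the unital versions of the classification and range theorems.

\section{Preliminaries}

Ideals are closed and two-sided, $\KKK$ denotes the compact operators, and $\Sigma$ denotes suspension. Bott periodicity is used without mention.

\subsection{Modules over a semilattice}
Let $S$ be a non-empty countable partially ordered set in which any two elements have a join. We call $\Theta\subseteq S$ \emph{open} if it is downward closed. The smallest open set containing $s$ is $\dn s=\{t\mid t\leq s\}$. We call an open set \emph{directed} if it is closed under joins; the empty set is allowed. The directed open sets are closed under intersection, and each non-empty one is an increasing union of sets $\dn s$.

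A \emph{module} is a covariant functor from $S$ to abelian groups, and a \emph{right module} is a contravariant one. Let $\Z[s]$ be the module with value $\Z$ at $t\geq s$ and $0$ elsewhere, so that $\Hom(\Z[s],M)=M(s)$. Direct sums of such modules are called \emph{free}. By Lazard's theorem for functor categories~\cite{OR}, a countable flat module is the direct limit of a sequence of finitely generated free modules. In particular, it has projective dimension at most one.

If all structure maps of a module $F$ are injective, we regard the groups $F(s)$ as subgroups of their direct limit and put $F(\Theta)=\sum_{s\in\Theta}F(s)$. We call such a module \emph{distributive} if $F(\Theta)\cap F(\Theta')=F(\Theta\cap\Theta')$ for all open $\Theta,\Theta'$.

\begin{lemma}\label{lem:distributive}
Let $F$ be a countable distributive module.
\begin{enumerate}
\item If $S$ satisfies the descending chain condition, then $F$ has projective dimension at most one.
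\item If $F(\Theta')/F(\Theta)$ is torsion-free for all open $\Theta\subseteq\Theta'$, then $F$ is flat.
\item The kernel of any surjection from a free module onto $F$ is flat.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), extend the order of $S$ to a well-ordering $(s_\alpha)$. The sets $\Theta_\alpha=\{s_\beta\mid\beta<\alpha\}$ are open, and $F_\alpha(t)=F(\Theta_\alpha\cap\dn t)$ defines a continuous exhaustive chain of submodules. Distributivity gives
\begin{equation}\label{eq:layers}
F_{\alpha+1}/F_\alpha\cong\Z[s_\alpha]\otimes\bigl(F(s_\alpha)/F(\dn s_\alpha\setminus\{s_\alpha\})\bigr).
\end{equation}
Resolving the abelian group on the right shows that this module has projective dimension at most one. By Auslander's lemma \cite[Proposition~3]{auslander}, so does $F$.

For (2) and (3), let $\Z_\Theta$ be the right module with value $\Z$ on the open set $\Theta$ and $0$ elsewhere. We claim that $\Z_\Theta\otimes_SF=F(\Theta)$ and $\Tor_i(\Z_\Theta,F)=0$ for $i>0$. This is clear for $\Theta=\dn s$ and passes to increasing unions, so it holds for directed open sets. If it holds for $\Theta$, $\Theta'$ and $\Theta\cap\Theta'$, then it holds for $\Theta\cup\Theta'$, by distributivity and the exact sequence
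\[
0\to\Z_{\Theta\cap\Theta'}\to\Z_\Theta\oplus\Z_{\Theta'}\to\Z_{\Theta\cup\Theta'}\to0.
\]
By induction it holds for finite unions of directed open sets, and hence in general.

Now let $L=(\Z_{\Theta'}/\Z_\Theta)\otimes\Z/n$ with $\Theta\subseteq\Theta'$ and $n\geq0$. The claim gives $\Tor_2(L,F)=0$. It also shows that $\Tor_1(L,F)$ is zero if $n=0$, and is the $n$-torsion subgroup of $F(\Theta')/F(\Theta)$ if $n>0$.

A finitely presented cyclic right module is the quotient of some $\Z_{\dn s}$ by finitely many elements $n_k\in\Z_{\dn s}(s_k)$. Its value at $t\leq s$ is $\Z/\gcd(n_k\mid k\in J(t))$, where $J(t)=\{k\mid t\leq s_k\}$. Listing the possible sets $J(t)$ by decreasing size yields a finite filtration whose quotients have the form $L$. Every right module is built from finitely presented cyclic ones by extensions and direct limits. Thus $\Tor_2(-,F)=0$, which gives (3), and $\Tor_1(-,F)=0$ under the hypothesis of (2).
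\end{proof}

\subsection{$C^*$-algebras over a space}
A \emph{$C^*$-algebra over a space $X$} is a $C^*$-algebra $A$ with a continuous map $\Prim(A)\to X$. It is \emph{tight} if this map is a homeomorphism. An open set $U$ determines an ideal $A(U)$, and a locally closed set $Y$ determines a subquotient $A(Y)$. We write $i_xD$ for the algebra $D$ placed over the point $x$. For an algebra $A$ over $S$, we let $\K_j(A)$ denote the module $s\mapsto\K_j(A(\dn s))$.

We work in the category $\E(S)$ of separable $C^*$-algebras over $S$ due to Dadarlat and Meyer~\cite{DM}. Its morphism group $\E(A,B)$ consists of the homotopy classes of asymptotic morphisms $\Sigma A\otimes\KKK\to\Sigma B\otimes\KKK$ that asymptotically map each distinguished ideal into the corresponding one. It is proved in \cite{DM} that $\E(S)$ is triangulated and that countable direct sums are coproducts. Evaluation at an open set is an exact functor to ordinary $\E$-theory. Moreover, a morphism is invertible if its evaluation at every open set is invertible \cite[Theorem~3.10]{DM}.

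Let $\Boot(S)$ consist of those $A$ for which all $A(\Theta)$ lie in the $\E$-theoretic bootstrap class. It is closed under suspensions, cones and countable sums. We call a countable direct sum of algebras $i_s\CC$ a \emph{free object}. Note that $\K_0(i_s\CC)=\Z[s]$ and $\K_1(i_s\CC)=0$.

\begin{lemma}\label{lem:E}
Let $B$ be a separable $C^*$-algebra over $S$.
\begin{enumerate}
\item If $C$ is free, then $\E(\Sigma^jC,B)\cong\Hom(\K_0(C),\K_j(B))$.
\item A morphism in $\Boot(S)$ that induces isomorphisms of the modules $\K_0$ and $\K_1$ is invertible.
\item Let $D\in\Boot(S)$. If $\K_1(D)=\K_1(B)=0$ and $\K_0(D)$ has projective dimension at most one, then $\E(D,B)\cong\Hom(\K_0(D),\K_0(B))$.
\end{enumerate}
\end{lemma}

\begin{proof}
An asymptotic morphism out of an algebra over the single point $s$ respects the distinguished ideals exactly when it takes values, asymptotically, in the ideal belonging to $\dn s$. Hence $\E(\Sigma^ji_s\CC,B)=\K_j(B(\dn s))$, and (1) follows.

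Let $Z$ be the cone of a morphism as in (2). By continuity, $\K_*(Z(\Theta))=0$ for directed $\Theta$. The Mayer--Vietoris sequence extends this to finite unions of directed open sets, and continuity to all open sets. So every $Z(\Theta)$ is zero in $\E$-theory, and the morphism is invertible.

For (3), choose a resolution $0\to Q_2\to Q_1\to\K_0(D)\to0$ by countable projective modules. By the Eilenberg swindle we may take them to be free. By (1), the resolution is induced by morphisms $C_2\to C_1\to D$ with $C_1,C_2$ free and zero composite. By (2), $D$ is the cone of $C_2\to C_1$. Since $\E(\Sigma C_2,B)=0$, the group $\E(D,B)$ is the kernel of $\Hom(Q_1,\K_0(B))\to\Hom(Q_2,\K_0(B))$.
\end{proof}

\subsection{Purely infinite $C^*$-algebras of real rank zero}
If $A$ has real rank zero, projections lift from its subquotients~\cite{BP}, so all exponential maps vanish. That is, for all ideals $I\subseteq J$ of $A$,
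\begin{equation}\label{eq:rr0}
\K_0(J)\to\K_0(J/I)\text{ is surjective},\qquad \K_1(I)\to\K_1(J)\text{ is injective}.
\end{equation}
The two statements are equivalent. Conversely, a separable purely infinite algebra with finitely many ideals has real rank zero if it satisfies \eqref{eq:rr0}; see~\cite{PR}.

\begin{definition}
Let $\Cl$ be the class of non-zero separable nuclear $C^*$-algebras of real rank zero all of whose ideals satisfy the UCT. For $A\in\Cl$, let $S(A)$ be the set of non-zero \emph{compact} ideals, that is, non-zero ideals generated by finitely many projections, ordered by inclusion.
\end{definition}

The set $S(A)$ is countable and has joins. Every ideal is the closed union of the compact ideals it contains, so the ideals of $A$ correspond to the directed open subsets of $S(A)$. Put $A(\Theta)=\overline{\sum_{s\in\Theta}s}$. This assignment preserves finite intersections and arbitrary suprema. It therefore makes $A$ a $C^*$-algebra over the sobrification of $S(A)$, which we do not distinguish from $S(A)$ since it has the same open sets. In this way $A\in\Boot(S(A))$.

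We need Kirchberg's theorem in the following form.

\begin{theorem}[Kirchberg, Gabe]\label{thm:KG}
Let $A,B\in\Cl$ be purely infinite, and identify $S(A)$ with $S(B)$ by an order isomorphism. Then every invertible $\alpha\in\E(A,B)$ is induced by an isomorphism $A\otimes\KKK\to B\otimes\KKK$. If $A$ and $B$ are unital and $\alpha$ maps $[1_A]$ to $[1_B]$, then $\alpha$ is induced by an isomorphism $A\to B$.
\end{theorem}

\begin{proof}
The order isomorphism extends to the ideal lattices, so $A$ and $B$ are tight over one space $X$. The pairs $(A(\Theta),B(\Theta))$ are exactly the pairs $(A(U),B(U))$ with $U\subseteq X$ open. Thus $\alpha$ is an $\E$-equivalence over $X$. For separable nuclear tight algebras, $\E$-theory and $\KK$-theory over $X$ agree~\cite{gabe:lifting}. A separable nuclear purely infinite algebra of real rank zero that is stable or unital absorbs $\Cuntz_\infty$ \cite{KR}. The assertion is now the classification of separable nuclear tight $\Cuntz_\infty$-absorbing algebras by $\KK(X)$-equivalence \cite{kirchberg,gabe}.
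\end{proof}

\section{$\K$-theory with obstruction class}

\begin{definition}
A \emph{triple} $(M_0,M_1,\delta)$ over $S$ consists of countable modules $M_0,M_1$ and a class $\delta\in\Ext^2(M_0,M_1)$. A \emph{morphism} to $(M_0',M_1',\delta')$ is a pair of homomorphisms $\varphi_j\colon M_j\to M_j'$ with $(\varphi_1)_*\delta=\varphi_0^*\delta'$. A homomorphism $F\to P$ \emph{represents} the triple if it fits into an exact sequence $0\to M_1\to F\to P\to M_0\to0$ of class $\delta$.
\end{definition}

Let $A$ be a separable $C^*$-algebra over $S$. A \emph{presentation} of $A$ is an exact triangle
\begin{equation}\label{eq:presentation}
D\xrightarrow{d}C\xrightarrow{\pi}A\xrightarrow{\partial}\Sigma D
\end{equation}
with $C$ free and $\K_0(\pi)$ surjective. Presentations exist by Lemma~\ref{lem:E}(1). The long exact sequence shows that $\K_1(D)=0$ and that
\begin{equation}\label{eq:twoext}
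0\to\K_1(A)\to\K_0(D)\to\K_0(C)\to\K_0(A)\to0
\end{equation}
is exact.

\begin{definition}[compare \cite{BM}]
Let $\delta(A)$ be the class of \eqref{eq:twoext}, and put
\[
\Kd(A)=\bigl(\K_0(A),\K_1(A),\delta(A)\bigr).
\]
For $A,B\in\Cl$, an \emph{isomorphism} $\Kd(A)\to\Kd(B)$ consists of an order isomorphism $S(A)\to S(B)$ and an isomorphism of triples over it.
\end{definition}

For $A\in\Cl$, one may take $\pi$ to be the $^*$-homomorphism given by a family of orthogonal projections in $A\otimes\KKK$ whose classes generate the module $\K_0(A)$. Then \eqref{eq:twoext} is the exact sequence of relative $\K$-theory for $\pi$.

\begin{lemma}\label{lem:natural}
The class $\delta(A)$ does not depend on the presentation, and $\Kd$ is a functor on $\E(S)$.
\end{lemma}

\begin{proof}
Let $\alpha\in\E(A,B)$, and let $D'\to C'\to B\to\Sigma D'$ be a presentation. By Lemma~\ref{lem:E}(1), $\alpha\pi$ lifts to a morphism $C\to C'$. Complete it to a morphism of triangles. The induced map between the sequences \eqref{eq:twoext} gives $\K_1(\alpha)_*\delta(A)=\K_0(\alpha)^*\delta(B)$. Independence of the presentation is the case $\alpha=1$.
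\end{proof}

\begin{proposition}\label{prop:key}
Let $A\in\Cl$, and let \eqref{eq:presentation} be a presentation over $S(A)$. Then $F=\K_0(D)$ is distributive. It has projective dimension at most one if either
\begin{enumerate}[label=\textup{(\alph*)}]
\item $S(A)$ satisfies the descending chain condition, or
\item $\K_1(A/I)$ is torsion-free for every ideal $I$ of $A$.
\end{enumerate}
\end{proposition}

\begin{proof}
For ideals $I$ and $J$, the map $\K_0(J)\to\K_0((I+J)/I)$ is surjective by \eqref{eq:rr0}. Hence $\K_0(I+J)$ is generated by the images of $\K_0(I)$ and $\K_0(J)$. By induction and continuity, $\K_0(C(\Theta))\to\K_0(A(\Theta))$ is surjective for every open set $\Theta$. So $\K_1(D(\Theta))=0$, and
\[
0\to\K_1(A(\Theta))\to\K_0(D(\Theta))\to\K_0(C(\Theta))
\]
is exact. An inclusion $\Theta\subseteq\Theta'$ induces an injection on the left-hand groups by \eqref{eq:rr0}, and on the right-hand groups since $C$ is free. It therefore induces an injection on the middle groups. Since $\K_1$ vanishes, the Mayer--Vietoris sequence of $D$ reads
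\[
0\to\K_0(D(\Theta\cap\Theta'))\to\K_0(D(\Theta))\oplus\K_0(D(\Theta'))\to\K_0(D(\Theta\cup\Theta'))\to0.
\]
Together with continuity, this shows that $\K_0(D(\Theta))=F(\Theta)$ and that $F$ is distributive.

In case (a) we apply Lemma~\ref{lem:distributive}(1). In case (b), let $\Theta\subseteq\Theta'$ and $Y=\Theta'\setminus\Theta$. The group $F(\Theta')/F(\Theta)=\K_0(D(Y))$ is an extension of a subgroup of the free group $\K_0(C(Y))$ by $\K_1(A(Y))$. The latter group embeds in $\K_1(A/A(\Theta))$, by \eqref{eq:rr0} for this quotient. So $F(\Theta')/F(\Theta)$ is torsion-free. By Lemma~\ref{lem:distributive}(2), $F$ is a countable flat module.
\end{proof}

\section{Classification}

\subsection{Classification by $\K$-theory with obstruction class}
The following lifting result does not require pure infiniteness.

\begin{proposition}\label{prop:lift}
Let $A\in\Cl$ satisfy \textup{(a)} or \textup{(b)} of Proposition~\ref{prop:key}, and let $B$ be a separable $C^*$-algebra over $S(A)$. Then every morphism $(\varphi_0,\varphi_1)\colon\Kd(A)\to\Kd(B)$ is induced by an element of $\E(A,B)$.
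\end{proposition}

\begin{proof}
Choose presentations of $A$ and $B$, using primes for the second. Put $F=\K_0(D)$, $P=\K_0(C)$ and $\Omega=\ker\K_0(\pi)$, and define $F',P',\Omega'$ likewise. Lift $\varphi_0$ to $g\colon P\to P'$. Then $g$ maps $\Omega$ to $\Omega'$.

Since $P$ is projective, $\Ext^2(\K_0(A),\K_1(B))\cong\Ext^1(\Omega,\K_1(B))$. Under this isomorphism, $(\varphi_1)_*\delta(A)$ is the push-out along $\varphi_1$ of $0\to\K_1(A)\to F\to\Omega\to0$. Similarly, $\varphi_0^*\delta(B)$ is the pull-back along $g$ of $0\to\K_1(B)\to F'\to\Omega'\to0$. These classes agree, so there is $f\colon F\to F'$ that extends $\varphi_1$ and satisfies $\K_0(d')f=g\K_0(d)$.

We have $D\in\Boot(S(A))$, and $F$ has projective dimension at most one. By Lemma~\ref{lem:E}, $f$ and $g$ are induced by morphisms $\beta\colon D\to D'$ and $\gamma\colon C\to C'$. The same lemma gives $\E(D,C')=\Hom(F,P')$, so $d'\beta=\gamma d$. Complete $(\beta,\gamma)$ to a morphism of triangles by $\alpha\colon A\to B$. Comparing the sequences \eqref{eq:twoext} gives $\K_j(\alpha)=\varphi_j$.
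\end{proof}

\begin{theorem}\label{thm:main}
Let $A,B\in\Cl$ be purely infinite. Assume one of the following:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $A$ has finitely many ideals or, more generally, its compact ideals satisfy the descending chain condition;
\item every quotient of $A$ has torsion-free $\K_1$-group.
\end{enumerate}
Then $A\otimes\KKK\cong B\otimes\KKK$ if and only if $\Kd(A)\cong\Kd(B)$. Every isomorphism $\Kd(A)\to\Kd(B)$ is induced by a stable isomorphism.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:natural}, $\Kd$ is invariant under stable isomorphism. An isomorphism of invariants lifts to $\E(A,B)$ by Proposition~\ref{prop:lift}. The lift is invertible by Lemma~\ref{lem:E}(2), so Theorem~\ref{thm:KG} applies.
\end{proof}

Ideals and quotients of an inductive limit are limits of ideals and quotients. So case (b) contains all countable inductive limits of purely infinite Cuntz--Krieger algebras.

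\begin{remark}\label{rem:needed}
Some hypothesis is needed. Let $N$ be a stable UCT Kirchberg algebra with $\K_0(N)=0$ and $\K_1(N)=\Z/2$, and let $H=\Cuntz_\infty\otimes\KKK$. Choose embeddings $\psi_0,\psi_1\colon N\to H$ representing the zero and the non-zero element of $\KK(N,H)=\Z/2$. Put
\[
B_\epsilon=\bigl\{((h_n),a)\in\ell^\infty(\mathbb N,H)\oplus N\bigm|h_n\to\psi_\epsilon(a)\bigr\}.
\]
These are purely infinite algebras in $\Cl$ with primitive ideal space $\mathbb N\cup\{\infty\}$. For both, $\K_0$ is the free module $\bigoplus_n\Z[\{n\}]$, so $\delta=0$. For both, $\K_1$ is $\Z/2$ on the compact open sets containing $\infty$ and zero on the others. But $\K_0(B_\epsilon;\Z/2)$ has an element with non-zero image in infinitely many simple quotients exactly when $\epsilon=1$.
\end{remark}

\subsection{Classification for arbitrary ideal lattices}
Let $Q_2\to Q_1\to Q_0$ be a complex of finitely generated free modules. It is given by two integer matrices with product zero, whose rows and columns are labelled by elements of $S$. Let $C_j$ be the free object with $\K_0(C_j)=Q_j$, and let $T'$ be the cone of $C_2\to C_1$. As $\E(\Sigma C_2,C_0)=0$, the morphism $C_1\to C_0$ extends uniquely to $T'\to C_0$. The cone $T$ of this extension is determined by the complex up to isomorphism.

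\begin{definition}
Let $\Lambda$ be the full subcategory of $\E(S)$ on these objects $T$; it depends only on $S$. For a separable $C^*$-algebra $A$ over $S$, let $\KL(A)$ be the contravariant additive functor $T\mapsto\E(T,A)$ on $\Lambda$. We call it \emph{$\K$-theory with coefficients in three-term complexes}. For $A,B\in\Cl$, an isomorphism $\KL(A)\to\KL(B)$ again includes an order isomorphism $S(A)\to S(B)$.
\end{definition}

The complexes $\Z[s]$ and $n\colon\Z[s]\to\Z[s]$, placed in suitable degrees, give the groups $\K_*(A(\dn s))$ and $\K_*(A(\dn s);\Z/n)$. Thus $\KL$ contains the total $\K$-theory of every compact ideal.

Call an object of $\E(S)$ \emph{finite} if it lies in the triangulated subcategory generated by the objects $i_s\CC$. Let $R$ be finite. By Lemma~\ref{lem:E}(1) and induction, $\E(R,-)$ has countable values and commutes with countable sums. It therefore takes the homotopy colimit of a sequence to the direct limit. The arguments below follow the usual pattern of Brown--Adams representability~\cite{neeman}; real rank zero is what makes three terms enough.

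\begin{lemma}\label{lem:factor}
Let $A\in\Cl$. Every morphism in $\E(S(A))$ from a finite object to $A$ factors through an object of $\Lambda$.
\end{lemma}

\begin{proof}
We begin with a general step. Let $Z\xrightarrow{d}C\to Z'\xrightarrow{\partial}\Sigma Z$ be exact with $C$ free. Suppose that all morphisms from finite objects to $Z$ factor through members of a class $\mathcal X$ of finite objects. We claim that any $h\colon R\to Z'$ with $R$ finite factors through the cone of a morphism from a member of $\mathcal X$ to a finitely generated free object.

Write $\partial h=(\Sigma u)w$ with $u\colon T'\to Z$, $T'\in\mathcal X$ and $w\colon R\to\Sigma T'$. The morphism $du$ factors through some $d_0\colon T'\to C_0$, where $C_0$ is a finite subsum of $C$. Since $C_0\to C$ is split injective, $(\Sigma d_0)w=0$. So $w$ lifts to the cone $T$ of $d_0$. Complete $u$ and $C_0\to C$ to a morphism of triangles by $T\to Z'$. The composite $h'\colon R\to T\to Z'$ satisfies $\partial h'=\partial h$. Hence $h-h'$ factors through $C$, and so through a finite subsum $C_0'$. Then $h$ factors through $T\oplus C_0'$, which is the cone of $(d_0,0)$. This proves the claim.

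Now take presentations $D\to C\to A\to\Sigma D$ and $D_1\to C_1\to D\to\Sigma D_1$. The module $\K_0(D_1)$ is the kernel of $\K_0(C_1)\to\K_0(D)$. It is flat by Proposition~\ref{prop:key} and Lemma~\ref{lem:distributive}(3), so it is the limit of a sequence of finitely generated free modules. By Lemma~\ref{lem:E}, $D_1$ is the homotopy colimit of the corresponding free objects. Every morphism from a finite object to $D_1$ therefore factors through a finitely generated free object. Applying the claim twice proves the lemma.
\end{proof}

\begin{theorem}\label{thm:general}
Let $A,B\in\Cl$ be purely infinite. Then $A\otimes\KKK\cong B\otimes\KKK$ if and only if $\KL(A)\cong\KL(B)$. Every isomorphism $\varphi\colon\KL(A)\to\KL(B)$ is induced by a stable isomorphism.
\end{theorem}

\begin{proof}
We construct a sequence $T_1\to T_2\to\cdots$ in $\Lambda$ with compatible morphisms $t_n\colon T_n\to A$, starting from $T_1=0$. Suppose we are given $t_n$, an element $k\colon\Sigma^ji_s\CC\to T_n$ with $t_nk=0$, and an element $a\colon\Sigma^{j'}i_{s'}\CC\to A$. Extend $t_n$ to the cone $R$ of $k$. By Lemma~\ref{lem:factor}, the resulting morphism $R\oplus\Sigma^{j'}i_{s'}\CC\to A$ factors through some $t_{n+1}\colon T_{n+1}\to A$ with $T_{n+1}\in\Lambda$. Then $k$ vanishes in $T_{n+1}$, and $a$ lifts to $T_{n+1}$.

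All groups involved are countable. So we can arrange that every $a$ is treated at some stage, as is the image of every $k$ arising at any stage. Then $\varinjlim\K_*(T_n)\cong\K_*(A)$. By Lemma~\ref{lem:E}(2), the morphisms $t_n$ exhibit $A$ as the homotopy colimit of the $T_n$.

The morphisms $\varphi(t_n)\colon T_n\to B$ are compatible, so there is $\alpha\in\E(A,B)$ with $\alpha t_n=\varphi(t_n)$ for all $n$. Any $h\colon T\to A$ with $T\in\Lambda$ has the form $t_ng$, and then $\varphi(h)=\varphi(t_n)g=\alpha h$. Thus $\alpha$ induces $\varphi$. It is invertible by Lemma~\ref{lem:E}(2), and Theorem~\ref{thm:KG} applies.
\end{proof}

\section{Range of $\K$-theory with obstruction class}

In this section $X$ is a non-empty finite $T_0$-space, and $U_x$ is the smallest open set containing $x$. We let $S$ be the set of non-empty open subsets of $X$, and extend modules by $M(\emptyset)=0$.

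We use the triangulated category $\KK(X)$ of Meyer and Nest, and its bootstrap class, which is generated by the objects $i_x\CC$. We need two facts from \cite{MN:bootstrap}. First,
\begin{equation}\label{eq:adjoint}
\KK(X;i_xD,B)\cong\KK(D,B(U_x)).
\end{equation}
Second, each object of the bootstrap class is $\KK(X)$-equivalent to a tight, stable, separable, nuclear, purely infinite algebra whose ideals satisfy the UCT. We call this algebra its \emph{tight model}. The continuous map $X\to S$, $x\mapsto U_x$, induces an exact functor $\KK(X)\to\E(S)$. So $\Kd$ can be computed from presentations formed in $\KK(X)$.

\begin{definition}
For a module $F$ and open sets $U,V\subseteq X$, let $F_{U,V}$ be the Mayer--Vietoris complex
\[
0\to F(U\cap V)\to F(U)\oplus F(V)\to F(U\cup V)\to0.
\]
The module $F$ is a \emph{flabby cosheaf} if its structure maps are injective and all $F_{U,V}$ are exact. A triple $(M_0,M_1,\delta)$, represented by $F\to P$, is \emph{exact} if the structure maps of $M_1$ are injective and $F_{U,V}\to P_{U,V}$ induces isomorphisms on homology for all $U,V$.
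\end{definition}

Two representing homomorphisms are connected by a chain of quasi-isomorphisms of two-term complexes. Hence exactness does not depend on the representative.

\begin{theorem}\label{thm:range}
For a triple $M=(M_0,M_1,\delta)$ over $S$, the following are equivalent:
\begin{enumerate}
\item $M\cong\Kd(A)$ for a purely infinite $A\in\Cl$ that is tight over $X$;
\item $M$ is represented by a homomorphism between countable flabby cosheaves;
\item $M$ is exact.
\end{enumerate}
\end{theorem}

\begin{proof}
Assume (1). As in Proposition~\ref{prop:key}, $\K_0(A(U))$ is generated by the images of the groups $\K_0(A(U_x))$ with $x\in U$. So there is a presentation $D\to C\to A\to\Sigma D$ in $\KK(X)$ in which $C$ is a sum of objects $i_x\CC$. Both $C$ and $D$ are algebras over $X$ with $\K_1=0$ on all open sets, so the Mayer--Vietoris complexes of their $\K_0$-modules are exact. The structure maps of $\K_0(C)$ are injective, and so are those of $\K_0(D)$, by \eqref{eq:rr0} and \eqref{eq:twoext}. This proves (2). Clearly (2) implies (3).

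Assume (3). Exactness at the right-hand end shows that $M_0(U)\oplus M_0(V)\to M_0(U\cup V)$ is always surjective. So there is a surjection $P\to M_0$ with $P$ a countable sum of modules $\Z[U_x]$. Since $P$ is projective, $M$ is represented by some $F\to P$. Now $P$ is a flabby cosheaf, so all $F_{U,V}$ are exact. The structure maps of $F$ are injective because those of $M_1$ and $P$ are. Thus $F$ is a countable flabby cosheaf.

Enumerate $X=\{x_1,\dots,x_n\}$ so that each $W_k=\{x_1,\dots,x_k\}$ is open, and put $F_k(U)=F(U\cap W_k)$. As in \eqref{eq:layers},
\[
F_k/F_{k-1}\cong\Z[U_{x_k}]\otimes\bigl(F(U_{x_k})/F(U_{x_k}\setminus\{x_k\})\bigr).
\]
The Horseshoe Lemma gives a resolution $0\to Q_2\to Q_1\to F\to0$ by countable sums of modules $\Z[U_x]$. By \eqref{eq:adjoint}, the complex $Q_2\to Q_1\to P$ is induced by a complex $C_2\to C_1\to C$ of sums of objects $i_x\CC$ in $\KK(X)$.

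Let $D$ be the cone of $C_2\to C_1$. Then $\K_0(D)=F$ and $\K_1(D)=0$. The morphism $C_1\to C$ extends to $D\to C$, and the extension induces the given map $F\to P$. Its cone therefore has invariant $M$. Let $A$ be the tight model of this cone. Since the structure maps of $M_1$ are injective, $A$ satisfies \eqref{eq:rr0} and so has real rank zero.
\end{proof}

\begin{corollary}
Consider the purely infinite algebras in $\Cl$ that are tight over $X$, up to stable isomorphism over $X$. The functor $\Kd$ puts them in one-to-one correspondence with the isomorphism classes of exact triples.
\end{corollary}

\section{Comparison with filtered $\K$-theory}

Let $A$ be a separable nuclear algebra over a finite space. For $Y$ locally closed, $U\subseteq Y$ relatively open and $Z=Y\setminus U$, there are $\KK$-classes
\[
A(U)\xrightarrow{i}A(Y)\xrightarrow{r}A(Z)\xrightarrow{\partial}\Sigma A(U).
\]
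We call the collection of all subquotients and all these classes the \emph{$\KK$-diagram} of $A$. A morphism of $\KK$-diagrams is a family of classes in $\KK(A(Y),B(Y))$ commuting with $i$, $r$ and $\partial$. An isomorphism of $\KK$-diagrams identifies the groups $\K_*(A(Y))$ and $\K_*(A(Y);\Z/n)$ with those of $B$, compatibly with all six-term sequences and all Bockstein operations.

\begin{theorem}\label{thm:example}
There are stable purely infinite algebras $A_0,A_1\in\Cl$, tight over a space with eleven points, whose $\KK$-diagrams are isomorphic although $A_0\not\cong A_1$.
\end{theorem}

\subsection{The construction}
Let $X$ have the points $o$, $\omega$ and $a_j,b_j,c_j$ for $j\in\Z/3$, with
\begin{gather*}
U_o=\{o\},\qquad U_{a_j}=\{o,a_j\},\qquad U_{b_j}=\{b_j\}\cup U_{a_{j+1}}\cup U_{a_{j-1}},\\
U_{c_j}=\{c_j\}\cup U_{b_{j+1}}\cup U_{b_{j-1}},\qquad U_\omega=X.
\end{gather*}
Put $V=\bigcup_jU_{b_j}$ and $W=X\setminus\{\omega\}$. Algebras over $V$ or $W$ are extended to $X$ by zero. Let $N=\Sigma\Cuntz_3$, so that $\K_0(N)=0$ and $\K_1(N)=\Z/2$.

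Let $R$ be the cone of the morphism $\bigoplus_ji_{c_j}\CC\to\bigoplus_ji_{b_j}\CC$ given on generators by $\gamma_j\mapsto\beta_{j+1}-\beta_{j-1}$. The groups $\K_1(R(Y))$ and $\K_0(R(Y))$ are the kernel and cokernel of the submatrix indexed by the points of $Y$. They are free, because the matrix is the incidence matrix of a directed graph. The exponential maps of $R$ vanish. Put $G'=R\otimes\Cuntz_3$. The cycle $\gamma_0+\gamma_1+\gamma_2$ gives a class $z\in\KK(N,G'(W))$ that is an isomorphism on $\K_1$.

Over $V$, let $P$ be the module with generators $t$ at $U_o$ and $l_j$ at $U_{a_j}$, and relations $2l_j=t$. Let $F=\bigoplus_j\Z[U_{b_j}]\otimes\Z/2$, and map its $j$th generator to $l_{j+1}-l_{j-1}$. Both modules are flabby cosheaves. Let $G''$ be the algebra that Theorem~\ref{thm:range} associates with $F\to P$. Computing kernels and cokernels, we find
\begin{equation}\label{eq:Gpp}
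\K_0(G''(U_{b_j}))=\Z,\qquad \K_1(G''(U_{b_j}))=\K_1(G''(U_{c_j}))=0,
\end{equation}
and $\K_1(G''(V))=\Z/2$. Choose $\zeta\in\KK(N,G''(V))$ inducing an isomorphism on $\K_1$.

Put $G=G'\oplus G''$, and let $e_0=(z,0)$ and $e_1=(z,\zeta)$ in $\KK(N,G(W))=\KK(X;i_\omega N,G)$. Take an exact triangle $N\to N'\to N\xrightarrow{\theta}\Sigma N$ with $\K_1(N')=\Z/4$ and $\K_0(N')=0$. For $\epsilon=0,1$, define $A_\epsilon$ as the tight model of the second term in an exact triangle
\[
G\xrightarrow{\iota_\epsilon}A_\epsilon\to i_\omega N\xrightarrow{(\Sigma e_\epsilon)\theta}\Sigma G.
\]
There is $m_\epsilon\colon i_\omega N'\to A_\epsilon$ such that $(e_\epsilon,m_\epsilon,1)$ is a morphism of triangles. The maps $\K_0(G(Y))\to\K_0(A_\epsilon(Y))$ are all surjective, and the exponential maps of $G$ vanish. So $A_\epsilon$ satisfies \eqref{eq:rr0} and belongs to $\Cl$.

\begin{lemma}\label{lem:nomap}
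Let $\sigma$ be a homeomorphism of $X$. Every $h\in\KK(X;\sigma_*G',G'')$ vanishes on $\K_1$.
\end{lemma}

\begin{proof}
The homeomorphism permutes the points $b_j$, and also the points $c_j$. So there is an exact triangle beginning $\bigoplus_ji_{b_j}\Cuntz_3\to\sigma_*G'\to\bigoplus_ji_{c_j}N$. By \eqref{eq:adjoint}, \eqref{eq:Gpp} and the UCT, $\KK(X;i_{b_j}\Cuntz_3,G'')=0$. Hence $h$ factors through $\bigoplus_ji_{c_j}N$. A morphism $i_{c_j}N\to G''$ acts on $\K_1$ through $\K_1(G''(U_{c_j}))=0$.
\end{proof}

\begin{lemma}\label{lem:map}
There is a morphism $(f_Y)$ from the $\KK$-diagram of $G'$ to that of $G''$ with $f_Wz=\zeta$.
\end{lemma}

\begin{proof}
It suffices to consider $Y\subseteq W$. Call $Y$ \emph{large} if the smallest open set containing it contains $V$. In that case $Y\cap V$ is closed in $V$, and we let $\zeta_Y\in\KK(N,G''(Y))$ be the image of $\zeta$.

An element of $\K_1(R(Y))$ is a sum $\xi=\sum_k\xi_k\gamma_k$, where $\xi_k=0$ if $c_k\notin Y$, and $\xi_{j+1}=\xi_{j-1}$ if $b_j\in Y$. Put $\lambda_Y(\xi)=\xi_{j+1}$ for any $j$ with $b_j\in Y$, and put $\lambda_Y=0$ if there is no such $j$. If there are two such $j$, all three coefficients agree, so $\lambda_Y$ is well defined. If $\lambda_Y\neq0$, then $Y$ contains two of the points $c_k$ and so is large. As $\K_*(R(Y))$ is free, we may view $\lambda_Y$ as an element of $\KK(R(Y),\Sigma\CC)$. Define
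\[
f_Y=\zeta_Y\circ(\lambda_Y\otimes1_{\Cuntz_3})\quad\text{if $Y$ is large},\qquad f_Y=0\quad\text{otherwise}.
\]
Then $f_Wz=\zeta$. Now let $U\subseteq Y$ be relatively open and $Z=Y\setminus U$. Note that $b_j\in Z$ implies $c_{j\pm1}\notin U$.

\emph{The maps $i$.} We have $\lambda_Yi=\lambda_U$. Indeed, if $U$ contains some $b_j$, we use this $j$ on both sides; otherwise both sides vanish by the preceding note. If $U$ is large, then $U\cap V=Y\cap V$ and $\zeta_Y=i\zeta_U$. If not, then $\lambda_U=0$. In both cases $f_Yi=if_U$.

\emph{The maps $r$.} Suppose $Z$ contains some $b_j$. Then $\lambda_Zr=\lambda_Y$. Either $Z$ is large and $\zeta_Z=r\zeta_Y$, or $\lambda_Z$ and $\lambda_Y$ are both zero. In both cases $f_Zr=rf_Y$. Suppose instead that $Z$ contains no $b_j$, so that $f_Z=0$. If $Y$ is not large, then $f_Y=0$. If $Y$ is large, then $Z\cap V$ is closed in $V$ and contains no $b_j$. It is therefore empty, and $G''(Z)=0$.

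\emph{The maps $\partial$.} We have $(\Sigma\lambda_U)\partial=0$, because the exponential maps of $R$ vanish and $\K_*(R(Z))$ is free. Also $\partial f_Z=0$: either $f_Z=0$, or $Z$ is large and $\partial\zeta_Z=\partial r\zeta_Y=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:example}}
The sequence
\[
0\to\K_1(G(W))\to\K_1(A_\epsilon(X))\to\Z/2\to0
\]
is the push-out of $0\to\Z/2\to\Z/4\to\Z/2\to0$ along $e_\epsilon$. Its class lies in $\K_1(G'(W))\oplus\K_1(G''(W))=(\Z/2)^2$ and equals $(1,\epsilon)$. An isomorphism $A_0\to A_1$ would induce a homeomorphism $\sigma$ of $X$ and a $\KK(X)$-equivalence $\sigma_*G\to G$ carrying $(1,0)$ to $(1,1)$. This contradicts Lemma~\ref{lem:nomap}.

It remains to compare the $\KK$-diagrams. By Lemma~\ref{lem:map}, $u_Y=\left(\begin{smallmatrix}1&0\\f_Y&1\end{smallmatrix}\right)$ is an automorphism of the $\KK$-diagram of $G$, and $u_We_0=e_1$. We define $\KK$-equivalences $\alpha_Y\colon A_0(Y)\to A_1(Y)$ such that, after evaluation at $Y$,
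\begin{equation}\label{eq:alpha}
\alpha_Y\iota_0=\iota_1u_Y,\qquad\alpha_Ym_0=m_1.
\end{equation}
If $\omega\notin Y$, take $\alpha_Y=\iota_1u_Y\iota_0^{-1}$. If $Y=\{\omega\}$, take the identity of $N$.

Any other $Y$ is closed and contains some $c_j$. Restriction to $c_j$ gives a left inverse of $e_\epsilon\colon N\to G(Y)$. Writing $G(Y)\cong N\oplus H$ accordingly, we get $A_\epsilon(Y)\cong N'\oplus H$ by the Five Lemma. So $A_\epsilon(Y)$ is the push-out of $G(Y)\leftarrow N\to N'$ in the additive category $\KK$. Since $u$ commutes with $r$, we have $u_Ye_0=e_1$. Hence there is a unique $\alpha_Y$ satisfying \eqref{eq:alpha}, and it is invertible.

For $Y\neq\{\omega\}$, a $\KK$-class out of $A_0(Y)$ is determined by its composites with $\iota_0$ and $m_0$. The morphisms $\iota_\epsilon$, $m_\epsilon$ and $u$ all commute with $i$, $r$ and $\partial$. By \eqref{eq:alpha}, $\alpha$ commutes with every such map whose source is not $A_0(\{\omega\})$.

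The only non-trivial maps left are the boundary classes $N\to\Sigma A_\epsilon(Y\setminus\{\omega\})$. These vanish on $\K$-theory, because $\K_1(A_\epsilon(Y))\to\K_1(N)$ is surjective. By the UCT they are determined by the associated short exact sequences of $\K_1$-groups. We have just shown that $\alpha$ intertwines these sequences. Thus $\alpha$ is an isomorphism of $\KK$-diagrams.\qed

\section{Unital algebras}

If $A\in\Cl$ is unital, then $A$ itself is a compact ideal. So the class $[1_A]$ lies in one of the groups of $\Kd(A)$ and of $\KL(A)$.

\begin{theorem}
\leavevmode
\begin{enumerate}
\item In Theorems~\ref{thm:main} and~\ref{thm:general}, suppose that $A$ and $B$ are unital. Then every isomorphism of invariants taking $[1_A]$ to $[1_B]$ is induced by an isomorphism $A\to B$.
\item Let $X$ be a non-empty finite $T_0$-space, $M$ an exact triple and $m\in M_0(X)$. Then there is a unital purely infinite $A\in\Cl$, tight over $X$, with $(\Kd(A),[1_A])\cong(M,m)$. It is unique up to isomorphism over $X$.
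\end{enumerate}
\end{theorem}

\begin{proof}
For (1), use the unital part of Theorem~\ref{thm:KG} in the last step of either proof.

For (2), Theorem~\ref{thm:range} gives a stable algebra $B$ with invariant $M$. It has real rank zero and finitely many ideals, so it contains a full projection. This projection is properly infinite, since $B$ is purely infinite. By the argument of Cuntz \cite[\S1]{cuntz}, every element of $\K_0(B(X))$ is then the class of a full projection. Choose such a projection $p$ with $[p]=m$, and put $A=pBp$. The inclusion $A\to B$ induces an isomorphism of $\Kd$ taking $[1_A]$ to $m$. Uniqueness follows from (1).
\end{proof}

\end{document}
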